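\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Div}{\operatorname{div}}
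\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Capillary method for varifolds]{Capillary method for varifolds and uniqueness of the $Y$-catenoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the stationary integral $n$-varifolds in $\RR^{n+1}$ that have two ends, have a multiplicity-two plane as a tangent cone at infinity, and are spanning, in the sense that the two sides of each end lie in different components of the complement. In every dimension they are the pairs of parallel planes, the catenoids and the $Y$-catenoids. No assumption is made on the singularities. This contains the uniqueness theorem of Haslhofer--Hershkovits--White, which excludes triple junctions, and that of Bernstein--Maggi, which concerns Plateau surfaces in $\RR^3$ with a cell structure.

In place of moving planes we use a family of minimizing capillary hypersurfaces. The main ingredient is a sharp Reilly-type estimate for their second variation, which holds in all dimensions and tolerates exceptional sets of small $(n-2)$-dimensional content.
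\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Schoen \cite{Schoen}, the catenoid is the only connected smooth minimal hypersurface with two regular ends. Among soap films there is a further example. Cut an $n$-dimensional catenoid with vertical axis along the sphere in its upper half where it makes the angle $\pi/3$ with the horizontal, and keep the part above this sphere. This part, its mirror image in the plane of the sphere, and the flat disk bounded by the sphere form a stationary varifold, the \emph{$Y$-catenoid}.

Schoen's theorem has been extended to singular surfaces in two ways. Haslhofer--Hershkovits--White \cite{HHW} treat stationary integral varifolds of any dimension, assuming that there are no triple junctions. Bernstein--Maggi \cite{BM} allow triple junctions and characterize the $Y$-catenoid. They assume that $n=2$, that only the two singularities of Plateau's laws occur, and that the surface has a \emph{cell structure}, so that no sheet has the same complementary region on both sides. They ask whether the cell structure is needed. Both proofs use moving planes, and a sheet with the same region on both sides can stop the moving plane. In a different direction, Bi \cite{Bi} has recently removed the assumption on the ends for smooth surfaces in $\RR^3$.

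Here we give a method that allows such sheets, as well as arbitrary singularities, in all dimensions.

\subsection{Uniqueness in the presence of triple junctions}

Let $n\ge2$, and let $M$ be a stationary integral $n$-varifold in $\RR^{n+1}$ with at least two ends and with a multiplicity-two plane as a tangent cone at infinity. Far from the origin, $M$ consists of two disjoint graphs (see Section \ref{sec_prelim}). They divide space near infinity into an upper, a middle and a lower region.

\begin{definition}[spanning]
We call $M$ \emph{spanning} if no path in $\RR^{n+1}\setminus M$ joins the middle region to the upper or to the lower region.
\end{definition}

This is the usual requirement that a soap film span its two boundary rings. The upper and lower regions may be joined to each other, as they are for the catenoid.

\begin{theorem}[Uniqueness of the catenoid and the $Y$-catenoid]\label{main_thm}
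Let $M$ be a stationary integral $n$-varifold in $\RR^{n+1}$, $n\geq 2$, such that
\begin{enumerate}
\item a plane of multiplicity two is a tangent cone of $M$ at infinity,
\item $M$ has at least two ends,
\item $M$ is spanning.
\end{enumerate}
Then $M$ is a pair of parallel planes, a catenoid, or a $Y$-catenoid.
\end{theorem}

Conversely, these three varifolds satisfy (1)--(3). Hypothesis (3) holds whenever the two sides of every regular point lie in different components of the complement. This is the case if $M$ has no triple junctions, since $M$ then bounds a region \cite[Sections 4 and 5]{HHW}. It is also the case if $M$ has a cell structure, or if $M$ can be oriented as a cycle modulo some integer $p\ge2$. Thus Theorem \ref{main_thm} contains the theorems on two-ended surfaces in \cite{HHW} and \cite{BM}. Unlike these conditions, (3) concerns only the two sides of the ends. It is a conclusion of the theorem that there are no additional walls inside any of the complementary regions.

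\begin{remark}
We have not been able to decide whether (3) follows from (1) and (2). Thus we do not obtain a classification with no topological hypothesis at all, and we answer the question of Bernstein--Maggi on two-ended surfaces only for spanning ones.
\end{remark}

\subsection{Capillary method for varifolds}

The horizontal disks inside a catenoid are minimal and meet it at constant angles. In their proof of the extrinsic Penrose inequality in $\RR^3$, Eichmair--Koerber \cite{EK} replaced these disks by minimizing capillary surfaces in a general mean convex region, and derived a differential inequality from the Gauss--Bonnet theorem. See \cite{CaiyanLi,LiXia} for related work. We adopt their idea. To reach all dimensions we replace Gauss--Bonnet by Reilly's formula \cite{Reilly,Ros}, and test the second variation with the square root of Weinberger's $P$-function \cite{Weinberger}. To account for triple junctions we let the contact angle depend on the point, as one does for capillary $\mu$-bubbles \cite{Gromov,ChaoLi}.\\

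\noindent\textbf{Description of the method.} Let $\nu_z$ be the vertical component of the unit normal. Stationarity under horizontal dilations gives the exact value of $\int_M(n-1+\nu_z^2)$ in a large slab. We prove a lower bound for the same integral, which leaves no room for additional sheets.

To do so, we approximate the outer region of $M$ by a smooth mean convex domain $N$. Across a triple junction the normal of $N$ turns by $\pi/3$. Hence there is a function $\varphi$ on $\partial N$ that vanishes along the unbounded faces of $M$, is close to $\pi/3$ along the bounded faces, and satisfies $H>|\nabla\varphi|$ away from a small set. Using capillary hypersurfaces with contact angle $\theta-\varphi$ and integrating in $\theta$, we obtain a sharp inequality in which $\partial N$ essentially carries the weight $\cos\varphi$. A bounded face occurs at most twice in $\partial N$, and $2\cos(\pi/3)=1$. So no part of $M$ is overcounted. Equality must hold, and it forces the ends to be catenoidal.\\

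Section \ref{sec_prelim} fixes notation and contains the dilation identity. We prove the Reilly-type estimate in Section \ref{sec_reilly} and the capillary inequality in Section \ref{sec_cap}. The domains $N$ are constructed in Section \ref{sec_approx}, and Theorem \ref{main_thm} is proved in Section \ref{sec_proof}.

\section{Preliminaries and notation}\label{sec_prelim}

We write $x=(x',z)\in\RR^n\times\RR$ and $\ee=\ee_{n+1}$. The $\Hh^n$-measure of a set $\Sigma$ is denoted by $|\Sigma|$. Throughout, $M$ satisfies the hypotheses of Theorem \ref{main_thm} and is not a pair of parallel planes. A point of density at least $2$ would make $M$ a cone, hence a double plane, which has one end. So the density is less than $2$ everywhere. In particular $M$ has multiplicity one, and we identify it with its support. By monotonicity, $|M\cap B(x,\rho)|\le C\rho^n$.

\subsection*{Singularities}
Let $\mathbf Y\subset\RR^2$ be the union of three rays meeting at equal angles, and let $\mathbf T\subset \RR^3$ be the cone over the edges of a regular tetrahedron. A \emph{model cone} is a hyperplane or a congruent copy of $\mathbf Y\times\RR^{n-1}$ or $\mathbf T\times\RR^{n-2}$, with multiplicity one. We use the following known results.

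\begin{enumerate}[(R1)]
\item (Allard \cite{Allard}, Simon \cite{SimonCyl}.) Stationary integral varifolds that converge to a multiplicity-one hyperplane are eventually, in smaller balls, graphs that converge smoothly. If they converge to $\mathbf Y\times\RR^{n-1}$, then in smaller balls they eventually consist of three minimal sheets meeting at equal angles along a common edge. The sheets are $C^1$ up to the edge and converge in $C^1$.
\item (Naber--Valtorta \cite{NV}.) Let $Z$ be the set of points of $M$ at which no tangent cone is translation invariant along an $(n-1)$-plane. Then $\dim Z\le n-2$, and for $\Hh^{n-2}$-almost every $q\in Z$ there is an $(n-2)$-plane $L_q$ along which every tangent cone at $q$ is invariant.
\item (\cite{AA,Heppes,Taylor}.) A stationary integral $2$-cone in $\RR^3$ of density less than $2$ is a plane, $\mathbf Y\times\RR$ or $\mathbf T$.
\end{enumerate}

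Thus $M\setminus Z$ consists of regular points and triple junctions, and $Z$ is closed. A stationary cone in a halfspace is a multiple of a plane. Hence
\begin{equation}\label{feet}
\text{every point of $M$ that is nearest to some $p\notin M$ is regular.}
\end{equation}

\subsection*{Ends}
Rotate so that the plane in (1) is horizontal. There are exactly two ends, each with a multiplicity-one plane as a tangent cone at infinity. So outside a compact set $M$ is the union of two graphs $u_-<u_+$ whose gradients tend to zero; see \cite[pp.~269--270]{SimonEnds} and \cite[Section 5]{HHW}. By the expansion of exterior minimal graphs \cite{Bers,Schoen}, and since the total vertical flux vanishes, there is a constant $\kappa$ with
\begin{equation}\label{expansion}
\nabla u_\pm=\pm\kappa\,\frac{x'}{|x'|^{n}}+O(|x'|^{-n}).
\end{equation}
The first variation formula for $z\ee$ gives
\[
\int_{M\cap\{|x'|<\rho\}}(1-\nu_z^2)=\kappa\rho^{1-n}\int_{|x'|=\rho}(u_+-u_-)+o(1)\qquad(\rho\to\infty).
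\]
If $\nu_z^2=1$ almost everywhere, stationarity makes $M$ invariant under horizontal translations, which we have excluded. Therefore $\kappa>0$. Let $z_\pm\in[-\infty,\infty]$ be the limit of $u_\pm$ at infinity. The convex hull property and the maximum principle \cite{SW} give $M\subset\{z_-<z<z_+\}$.

A \emph{face} is a component of $\reg M$. Let $S_\pm$ be the face containing the graph of $u_\pm$; possibly $S_+=S_-$. Put $S=S_+\cup S_-$ and $D=\reg M\setminus S$. The sets $D$ and $Z$ are bounded.

The \emph{outer region} $U$ is the union of the components of $\RR^{n+1}\setminus M$ that contain the upper and the lower region. The number of sides of a face that border on $U$ is constant along the face. Hence the spanning hypothesis gives
\begin{equation}\label{onesided}
\text{exactly one side of $S$ borders on $U$.}
\end{equation}
It also shows that $U\cap\{t\le z\le t'\}$ is bounded whenever $z_-<t<t'<z_+$. On $S$ we let $\nu$ point into $U$.

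\begin{lemma}[dilation identity]\label{lem_dilation}
For large $r$ there are heights $t_\pm\in(z_-,z_+)$ and an angle $\theta_0>0$, with $t_\pm\to z_\pm$ and $\theta_0\to0$ as $r\to\infty$, such that the following holds. The set $M\cap\{\pm z\ge\pm t_\pm\}$ lies in the graph of $u_\pm$, and $\cos\theta_0<\pm\nu_z<1$ on it. Moreover, with $a=|U\cap\{z=t_+\}|+|U\cap\{z=t_-\}|$,
\begin{equation}\label{dilation}
\int_{M\cap\{t_-\le z\le t_+\}}(n-1+\nu_z^2)=na\cos\theta_0+O(r^{1-n}).
\end{equation}
\end{lemma}

\begin{proof}
Let $t_\pm=u_\pm(r\ee_1)$. By \eqref{expansion}, the level set $\{u_\pm=t_\pm\}$ is a radial graph on which $|x'|=r+O(1)$, and it bounds $U\cap\{z=t_\pm\}$. On the graphs,
\[
|\nu_z|=1-\tfrac12\kappa^2|x'|^{2-2n}+O(|x'|^{1-2n}).
\]
So we can take $\cos\theta_0=1-\frac12\kappa^2r^{2-2n}-Cr^{1-2n}$ with $C$ large. The vector field $(x',0)$ has tangential divergence $n-1+\nu_z^2$. Hence the integral in \eqref{dilation} equals the integral of $|\nu_z|\,x'\cdot m$ over the two level sets, where $m$ is their outer normal in $\RR^n$. There $|\nu_z|=\cos\theta_0+O(r^{1-2n})$, while $x'\cdot m$ is positive and has integral $na=O(r^n)$.
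\end{proof}

\section{Reilly inequality for minimal hypersurfaces}\label{sec_reilly}

Let $\Sigma$ be a smooth two-sided minimal hypersurface with boundary. Write $A$ for its second fundamental form, $\eta$ for its outer conormal, and $h=\Div_{\partial\Sigma}\eta$. This section concerns the quadratic form
\[
Q(F)=\int_\Sigma\big(|\nabla F|^2-|A|^2F^2\big)+\int_{\partial\Sigma}hF^2 .
\]

\begin{theorem}[Reilly inequality with cutoff]\label{thm_reilly}
Suppose that $\Sigma\subset B(0,R)$ has finite area. Let $\chi:\RR^{n+1}\to[0,1]$ be smooth with $\Sigma\cap\spt\chi$ compact, let $L\ge\max\{R,1\}$, and put
\[
\epsilon=\frac{R^2|\Sigma|}{L^2}+L^2\int_\Sigma\big(1-\chi+|D\chi|+|D\chi|^2+|D^2\chi|\big).
\]
Then there is a smooth function $F$ on $\Sigma$, supported in $\spt\chi$, such that
\[
\int_{\partial\Sigma}F\ge|\Sigma|-C(n)\epsilon,\qquad Q(F)\le\frac{n-1}{n}|\Sigma|+C(n)\epsilon .
\]
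\end{theorem}

If $\Sigma$ is compact and $\chi=1$, one can take $F=(|\nabla\zeta|^2-2\zeta/n)^{1/2}$, where $\Delta\zeta=1$ and $\zeta=0$ on $\partial\Sigma$. We have no bound for $\nabla\zeta$ near the set to be cut off, so we modify the equation where the gradient is large.

\begin{proof}
Let $\Sigma'\subset\Sigma$ be a compact smooth domain containing a neighborhood of $\Sigma\cap\spt\chi$ in $\Sigma$. Given $\sigma\in(0,1)$, choose a smooth concave function $\Phi$ with $\Phi(s)=s$ for $s\le L$ and $\Phi'(s)=\sigma$ for $s\ge L+1$. The uniformly elliptic problem
\[
\Div V=1\ \text{ in }\Sigma',\qquad \zeta=0\ \text{ on }\partial\Sigma',\qquad\text{where } V=\Phi(|\nabla\zeta|)\frac{\nabla\zeta}{|\nabla\zeta|},
\]
has a smooth solution \cite{LU}. Put $s=|\nabla\zeta|$ and $v=|V|\le s$. Then $\zeta<0$ in the interior, and $V=v\eta$ with $v>0$ on the boundary. Define the Lipschitz function
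\[
f=\max\Big\{v,\ \min\big\{L,\ (v^2-2\zeta/n)^{1/2}\big\}\Big\}.
\]
It satisfies $v\le f\le\max\{v,L\}$, and $f=v$ on the boundary.

Since $\Sigma$ is minimal and $L\ge R$, the function $(|x|^2-R^2)/2n$ solves the same equation as $\zeta$. By comparison $|\zeta|\le R^2$, and so $\int vs=-\int\zeta\le R^2|\Sigma|$. Thus $|\{v\ge L\}|\le\epsilon$. Moreover $v\le 2L+\sigma s$, so $v^2\le3\sigma vs$ where $v>3L$. Fixing $\sigma$ sufficiently small, we obtain
\begin{equation}\label{small}
|\{v\ge L\}|+\int(1+f^2)\big(|D\chi|+|D\chi|^2+|D^2\chi|\big)\le C\epsilon .
\end{equation}

Almost everywhere $s>0$. There, take an orthonormal frame with $e_n=\nabla\zeta/s$, and put $w=\nabla v-e_n/n$. Concavity gives $b:=\Phi(s)/s\ge\Phi'(s)>0$. We have $\nabla_iV_j=b\zeta_{ij}$ for $j<n$, and $\nabla_iV_n=\Phi'\zeta_{in}=\nabla_iv$. Using $\Div V=1$, we get
\begin{equation}\label{kato}
\sum_{i,j}\nabla_iV_j\nabla_jV_i\ge\frac{(1-\nabla_nv)^2}{n-1}+2\sum_{i<n}(\nabla_iv)^2+(\nabla_nv)^2\ge\frac1n+\frac n{n-1}|w|^2 .
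\end{equation}
Where $v<L$ we have $\nabla(v^2-2\zeta/n)=2vw$. Therefore, almost everywhere,
\begin{equation}\label{gradf}
|\nabla f|\le|w|+1_{\{v\ge L\}} .
\end{equation}

The Ricci curvature of $\Sigma$ is $-A^2$, so
\[
\Div(V-\nabla_VV)=1-\sum_{i,j}\nabla_iV_j\nabla_jV_i+|A(V)|^2 .
\]
On the boundary, $(V-\nabla_VV)\cdot\eta=v\Div_{\partial\Sigma}V=hv^2$. Since $A$ is trace free, $|A(V)|^2\le\frac{n-1}n|A|^2v^2$. Multiplying by $\psi=\chi^2$, integrating and using \eqref{kato}, we find
\begin{equation}\label{reilly}
\int_{\partial\Sigma}\psi hf^2\le\int\psi\Big(\frac{n-1}n-\frac n{n-1}|w|^2+\frac{n-1}n|A|^2f^2\Big)+\int\nabla\psi\cdot(V-\nabla_VV).
\end{equation}
The field $(V\cdot\nabla\psi)V-v^2\nabla\psi$ is tangent to the boundary, so its divergence integrates to zero. Hence the last term in \eqref{reilly} equals
\[
\int\big(2V\cdot\nabla\psi-2v\nabla v\cdot\nabla\psi+\nabla^2\psi(V,V)-v^2\Delta\psi\big).
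\]
Here $|\nabla v|\le|w|+1$ and $|\nabla^2\psi|\le C(|D\chi|^2+|D^2\chi|+\chi|D\chi||A|)$. By Young's inequality and \eqref{small}, this term is at most
\[
\int\psi\Big(\frac1{2n}|w|^2+\frac1n|A|^2f^2\Big)+C\epsilon .
\]
In the same way, \eqref{gradf} gives $\int|\nabla(\chi f)|^2\le(1+\frac1{2n})\int\psi|w|^2+C\epsilon$. Since $1+\frac1n\le\frac n{n-1}$, adding up yields $Q(\chi f)\le\frac{n-1}n|\Sigma|+C\epsilon$. Finally,
\[
\int_{\partial\Sigma}\chi f=\int\Div(\chi V)\ge|\Sigma|-C\epsilon .
\]
Take $F=\chi\tilde f$, where $\tilde f$ is a smooth approximation of $f$ in $H^1(\Sigma')$.
\end{proof}

\section{Capillary inequality for mean convex containers}\label{sec_cap}

This section is independent of $M$. Fix $R\ge1$, an angle $\theta_0\in(0,\pi/2)$ and heights $t_-'<t_-<t_+<t_+'$.

\begin{definition}[container]\label{def_container}
An \emph{$\eps$-container} consists of an open set $N\subset B(0,R)\cap\{t_-'<z<t_+'\}$ and a smooth function $\varphi:\partial N\to[0,\pi/3]$. Here $\partial N$ denotes the boundary within the open slab, and is required to be smooth. Its inner unit normal $\nu$ and mean curvature $H$ must satisfy:
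\begin{enumerate}[(i)]
\item $H>0$ everywhere;
\item $H>|\nabla\varphi|$ outside finitely many \emph{exceptional} open balls, whose radii satisfy $\rho_i\le\eps$ and $\sum\rho_i^{n-2}\le\eps$;
\item $\varphi=0$ and $\cos\theta_0<\pm\nu_z<1$ on $\partial N\cap\{\pm z\ge\pm t_\pm\}$.
\end{enumerate}
We put $W=\partial N\cap\{t_-\le z\le t_+\}$ and $a(N)=|N\cap\{z=t_+\}|+|N\cap\{z=t_-\}|$.
\end{definition}

For $c\in[0,1]$ define
\[
k_\theta(c,\varphi)=2c\sin\theta-\sin(2\theta-\varphi),\qquad
\Psi(c,\varphi)=(n-1)\cos\varphi+\int_\varphi^{\pi/2}k_\theta(c,\varphi)_+\,d\theta .
\]

\begin{lemma}[weights]\label{lem_weights}
We have $\Psi(c,0)=n-1+c^2$. Moreover $2\Psi(c,\pi/3)\le n-1+c^2$, with equality only for $c\in\{0,1\}$.
\end{lemma}

\begin{proof}
The first assertion follows from $k_\theta(c,0)=2\sin\theta\,(c-\cos\theta)$. On $[\pi/3,\pi/2]$ the measure $2\sin\theta\,d\theta$ has mass one. The function $\sin(2\theta-\pi/3)/(2\sin\theta)$ has mean $1/2$ for this measure, and takes values in $[\sqrt3/4,1/\sqrt3]$. So for $c\ge1/\sqrt3$ the integral in $\Psi(c,\pi/3)$ equals $c-\frac12=\frac12c^2-\frac12(1-c)^2$. For $0<c<1/\sqrt3$ it is at most $(c-\sqrt3/4)_+$. This is less than $c^2/2$, because $c-c^2/2<1/\sqrt3-1/6<\sqrt3/4$.
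\end{proof}

\begin{theorem}[capillary inequality]\label{thm_cap}
There is $C_0=C_0(n,R)$ such that every $\eps$-container with $\eps<R^{-4}$ satisfies
\[
\Dd:=\int_W\Psi(|\nu_z|,\varphi)-n\,a(N)\cos\theta_0+C_0\sqrt\eps\ \ge\ 0 .
\]
Moreover, let $B\subset\{t_-<z<t_+\}$ be a ball of radius $\rho$ with $\varphi=0$ on $W\cap B$. Let $X$ be a smooth, horizontal, divergence free vector field with compact support in $B$ and $|X|\le1$. Then
\begin{equation}\label{stability}
\Big(\int_W\min\{|\nu_z|,\cos\theta_0\}\,X\cdot\nu\Big)^2\le C(n)\big(\rho^n+|W\cap B|\big)\,\Dd .
\end{equation}
\end{theorem}

\begin{proof}
Write $a=a(N)$. Let $\Cc_+$ be the class of sets $\Omega\subset N$ of finite perimeter in $N$ with $N\cap\{z>t_+\}\subset\Omega\subset\{z>t_-\}$. Define $\Cc_-$ likewise by $N\cap\{z<t_-\}\subset\Omega\subset\{z<t_+\}$. For such $\Omega$ put $\Sigma=N\cap\partial^*\Omega$ and $T=W\cap\partial^*\Omega$, and let $\nn$ be the normal of $\Sigma$ pointing into $\Omega$. For $\theta\in(\theta_0,\pi/2)$ consider
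\[
E(\theta,\Omega)=|\Sigma|+\int_T\beta(\theta-\varphi),\qquad\beta(s)=\cos(s_+).
\]
The coefficient is continuous with values in $(0,1]$, so $E(\theta,\cdot)$ is lower semicontinuous and has minimizers $\Omega_\pm\in\Cc_\pm$. Let $\Ee(\theta)$ be the sum of the two minima. Since $\beta$ is concave and Lipschitz on $(-\infty,\pi/2]$, the function $\Ee$ is concave and Lipschitz. Comparison with the horizontal slices at heights $t_\pm$ gives $\Ee\le a$.

\begin{claim}[properties of minimizers]\label{claim_min}
The following hold.
\begin{enumerate}[\upshape(a)]
\item $|\Sigma_\pm\cap B(x,\rho)|\le C(n)\rho^n$ for every ball, and $|T_+\cap T_-|=0$.
\item If the boundary energy is extended to all of $\partial N$, then $\Omega_\pm$ is minimizing under all changes compactly supported in $\{t_-'<z<t_+'\}$.
\item The support of $\Omega_\pm$ does not meet $\{\varphi>\theta\}$. It meets $\{\varphi=\theta\}$ only inside the exceptional balls.
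\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_min}]
By symmetry it suffices to consider $\Omega_+$.

(a) For the area bound, compare with $\Omega_+\setminus(B(x,\rho)\cap\{z<t_+\})$. Next, the sets $\Omega_\pm\setminus\Omega_\mp$ belong to $\Cc_\pm$. The sum of their perimeters in $N$ is at most $|\Sigma_+|+|\Sigma_-|$, and their traces are $T_\pm\setminus T_\mp$. Since $\beta>0$, minimality gives $|T_+\cap T_-|=0$.

(b) Given a competitor $\tilde\Omega$, apply the divergence theorem to $\ee$ on the set $P=(N\setminus\tilde\Omega)\cap\{z>t_+\}$. By Definition \ref{def_container}(iii),
\[
|\tilde\Sigma\cap\{z>t_+\}|\ge|\partial^*P\cap\{z=t_+\}|+\cos\theta\,|\partial^*P\cap\partial N| .
\]
So adding $P$ to $\tilde\Omega$ does not increase the energy. In the same way, removing $\tilde\Omega\cap\{z<t_-\}$ does not increase it. The resulting set is in $\Cc_+$.

(c) Suppose that $\varphi(p)=\theta$ and $H(p)>|\nabla\varphi(p)|$. Take orthonormal coordinates centered at $p$, with the $y_1,\dots,y_n$-axes tangent to $\partial N$ and $\nabla\varphi(p)$ along the $y_1$-axis. Choose $b_i>0$ with $b_1>|\nabla\varphi(p)|$ and $\sum b_i<H(p)$. Near $p$, put
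\[
g=\dist(\cdot,\partial N)+\tfrac12\sum b_iy_i^2,\qquad\xi=\nabla g/|\nabla g| .
\]
Then $\Div\xi<0$ near $p$. On $\partial N$ the angle between $\xi$ and $\nu$ is $(\sum b_i^2y_i^2)^{1/2}+O(|y|^2)$, which is at least $|\theta-\varphi|$ near $p$. Hence $\xi\cdot\nu\le\beta(\theta-\varphi)$. If instead $\varphi(p)>\theta$, the same two inequalities hold for any small $b_i>0$, because $\beta=1$ near $p$. In either case the divergence theorem gives, for almost every small $t>0$,
\[
E(\theta,\Omega_+\setminus\{g<t\})-E(\theta,\Omega_+)\le\int_{\Omega_+\cap\{g<t\}}\Div\xi .
\]
Thus $\Omega_+\cap\{g<t\}$ is a null set.
\end{proof}

Call $\theta$ \emph{good} if $\Ee$ is twice differentiable at $\theta$ and $|\{\varphi=\theta\}|=0$. Almost every $\theta$ is good. For good $\theta$ choose minimizers, and put $I=|\Sigma_+|+|\Sigma_-|$, $T=T_+\cup T_-$ and $\gamma=\theta-\varphi$. By Claim \ref{claim_min}, $\gamma>0$ almost everywhere on $T$, and
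\begin{equation}\label{first}
\Ee=I+\int_T\cos\gamma,\qquad\Ee'=-\int_T\sin\gamma .
\end{equation}

\begin{claim}[differential inequality]\label{claim_ode}
For good $\theta$,
\[
\Ee''+\Ee\le-\frac{I}{n-1}+C(n,R)\sqrt\eps .
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_ode}]
Let $\Omega$ be one of the two minimizers. We use the regularity theorem for minimizers of the capillary energy with a smooth coefficient in $(-1,1)$ \cite{DM,CEL}: off a closed set of dimension at most $n-4$, the closure of $\Sigma$ is a smooth minimal hypersurface with boundary, meeting $\partial N$ at the prescribed angle. By Claim \ref{claim_min}(b),(c), this applies near every point outside the exceptional balls.

Cover the singular points outside the exceptional balls by finitely many further balls, again with $\rho_i\le\eps$ and $\sum\rho_i^{n-2}\le\eps$. There is a smooth $\chi:\RR^{n+1}\to[0,1]$ that vanishes near the closures of the balls of both families and satisfies
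\[
1-\chi+|D\chi|+|D\chi|^2+|D^2\chi|\le C\sum_i\rho_i^{-2}1_{B(x_i,C\rho_i)} .
\]
To construct it, cover each ball by dyadic cubes of comparable size and multiply the standard cutoffs of the distinct cubes. The estimate holds because the cutoffs of each size have bounded overlap; cf.\ \cite{HP}. Apply Theorem \ref{thm_reilly} to the part of $\overline\Sigma$ outside the closed balls, with $L=\eps^{-1/4}$. By Claim \ref{claim_min}(a), we obtain $F$ with
\begin{equation}\label{testF}
\int_{\partial\Sigma}F\ge|\Sigma|-C\sqrt\eps,\qquad Q(F)\le\frac{n-1}n|\Sigma|+C\sqrt\eps .
\end{equation}

Let $\Omega^t$ be the deformation of $\Omega$ by a vector field that is tangent to $\partial N$, is supported near $\spt F$, and has normal component $F\nn$ on $\Sigma$. We recall the computation of the second variation; cf.\ \cite{RS}. Along $\partial\Sigma$ we have $\nu=\cos\gamma\,\nn-\sin\gamma\,\eta$, and $\mu=\sin\gamma\,\nn+\cos\gamma\,\eta$ points into $T$. If $\gamma_t$ is the contact angle and $F_t$ the normal speed at time $t$, then
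\[
\partial_tE=-\int_{\Sigma^t}H_{\Sigma^t}F_t+\int_{\partial\Sigma^t}\big(\cos\gamma_t-\cos(\theta-\varphi)\big)\frac{F_t}{\sin\gamma_t}.
\]
Let $\II$ be the second fundamental form of $\partial N$. At $t=0$,
\[
\frac d{dt}(\gamma_t+\varphi)=\big(\II(\mu,\mu)-\cos\gamma\,A(\eta,\eta)+\partial_\mu\varphi\big)\frac F{\sin\gamma}-\partial_\eta F .
\]
Tracing $\II$ over $\partial\Sigma$ gives $H=\II(\mu,\mu)-\cos\gamma\,A(\eta,\eta)+h\sin\gamma$. Hence, at $t=0$, we have $\partial_tE=0$ and
\[
\partial_\theta\partial_tE=\int_{\partial\Sigma}F,\qquad
\partial_t^2E=Q(F)-\int_{\partial\Sigma}\frac{H+\partial_\mu\varphi}{\sin\gamma}F^2\le Q(F).
\]
Put $\lambda=n/(n-1)$. Then $\Ee(\theta+s)\le\sum_\pm E(\theta+s,\Omega_\pm^{-\lambda s})$, with equality at $s=0$. Comparing the second order terms and using \eqref{testF}, we get
\[
\Ee''\le-\int_T\cos\gamma-2\lambda I+\lambda I+C\sqrt\eps .
\]
Together with \eqref{first} this proves the claim.
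\end{proof}

We now integrate this inequality. Let $\tau=\sum_\pm\int_{\Sigma_\pm}(1\mp\nn\cdot\ee)\ge0$. The divergence theorem for $\pm\ee$ on $\Omega_\pm$ gives
\begin{equation}\label{calibration}
I=a+\tau-\int_{T_+}\nu_z+\int_{T_-}\nu_z\ge a+\tau-\int_T|\nu_z| .
\end{equation}
Consider $G=(n-2)\cos\theta\,\Ee-(n-1)\sin\theta\,\Ee'$, and abbreviate $k_\theta=k_\theta(|\nu_z|,\varphi)$. For good $\theta$, Claim \ref{claim_ode}, \eqref{first} and \eqref{calibration} give
\begin{align*}
G'&=-(n-1)\sin\theta\,(\Ee''+\Ee)+\sin\theta\,\Ee-\cos\theta\,\Ee'\\
&\ge2I\sin\theta+\int_T\sin(2\theta-\varphi)-C\sqrt\eps\ \ge\ 2(a+\tau)\sin\theta-\int_Tk_\theta-C\sqrt\eps .
\end{align*}
Thus the measurable function
\[
\Gamma(\theta)=G'(\theta)-2a\sin\theta+\int_{W\cap\{\varphi<\theta\}}(k_\theta)_++C\sqrt\eps
\]
satisfies
\begin{equation}\label{defect}
\Gamma(\theta)\ge2\tau\sin\theta+\int_{W\cap\{\varphi<\theta\}}|k_\theta|\,\big|1_T-1_{\{k_\theta>0\}}\big|\ge0 .
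\end{equation}
By \eqref{first}, $\limsup G\le(n-1)\int_W\cos\varphi$ as $\theta\to\pi/2$ through good values. On the other hand, for good $\theta$,
\[
G=(n-1)\Big(I\cos\theta+\int_T\cos\varphi\Big)-\Ee\cos\theta\ge(n-2)\,a\cos\theta .
\]
Here we used that $\varphi<\theta$ on $T$, that $I+|T|\ge a$, and that $\Ee\le a$. Since $\Ee$ is concave, the singular part of the derivative of $G$ is nonnegative. Therefore
\[
\int_{\theta_0}^{\pi/2}G'\,d\theta\le(n-1)\int_W\cos\varphi-(n-2)\,a\cos\theta_0 .
\]
By the definition of $\Psi$, this gives $0\le\int_{\theta_0}^{\pi/2}\Gamma\,d\theta\le\Dd$ for a suitable $C_0$.

It remains to prove \eqref{stability}. Let $\sigma>0$. Since $X$ is horizontal, we have $|X\cdot\nn|\le\sigma+(1\mp\nn\cdot\ee)/\sigma$. Since $X$ is divergence free, Claim \ref{claim_min}(a) gives
\[
\Big|\int_TX\cdot\nu\Big|=\Big|\sum_\pm\int_{\Sigma_\pm}X\cdot\nn\Big|\le C\sigma\rho^n+\frac\tau\sigma .
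\]
On $W\cap B$ we have $k_\theta=2\sin\theta\,(|\nu_z|-\cos\theta)$. So by \eqref{defect},
\[
\Big|\int_{W\cap\{|\nu_z|>\cos\theta\}}X\cdot\nu\Big|\le C\sigma\rho^n+\frac{\Gamma(\theta)}{\sigma\sin\theta}+\Big|W\cap B\cap\big\{\big||\nu_z|-\cos\theta\big|\le\sigma\big\}\Big| .
\]
Integrate against $\sin\theta\,d\theta$ over $(\theta_0,\pi/2)$. It follows that the integral in \eqref{stability} has absolute value at most $C\sigma(\rho^n+|W\cap B|)+\Dd/\sigma$. Optimizing in $\sigma$ completes the proof.
\end{proof}

\section{Approximation of the outer region}\label{sec_approx}

We return to $M$ and construct containers inside $U$. Let $d=\dist(\cdot,M)$. Let $\Kk$ be the set of pairs $(p,\nu)\in U\times\mathbb S^n$ with $p-d(p)\nu\in M$. By \eqref{feet}, $\Kk$ is the disjoint union of two relatively closed sets $\Kk_S$ and $\Kk_D$, according to whether the point $p-d(p)\nu$ lies in $S$ or in $D$.

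Fix $\alpha\in(0,\pi/3)$. Let $\Bb$ be the set of $p\in U$ for which there are $(p,\nu)\in\Kk_S$ and $(p,\nu')\in\Kk_D$ with $\angle(\nu,\nu')\le\alpha$. This set is closed in $U$. It consists of the points where a level set of $d$ passes from $S$ to $D$ without turning enough.

\begin{lemma}[shallow corners are rare]\label{lem_bad}
For every $\eps\in(0,1)$ there is an open set $O\supset M$ such that $\Bb\cap O$ can be covered by open balls of radii $\rho_i\le\eps$ with $\sum\rho_i^{n-2}\le\eps$.
\end{lemma}

\begin{proof}
Suppose that translated and rescaled copies of $M$ converge to a model cone $\mathbf C$, and that points $p_k$ of the corresponding copies of $\Bb$ converge to $p$. We claim that $\mathbf C$ is a copy of $\mathbf T\times\RR^{n-2}$ and that $p$ lies on its spine $\{0\}\times\RR^{n-2}$.

Suppose first that $p\notin\mathbf C$. The component of the complement containing $p$ is a convex polyhedron in which the normals of distinct facets make the angle $\pi/3$. Since $\alpha<\pi/3$, the two nearest points of $p_k$ subconverge to the same regular point of $\mathbf C$. By (R1) they eventually lie in the same face, a contradiction. Suppose next that $p$ is a regular point or a triple junction of $\mathbf C$. Rescale again about $p_k$, so that its distance to the varifold becomes one. By (R1), a subsequence converges to a hyperplane or to a copy of $\mathbf Y\times\RR^{n-1}$, and we are back in the first case. This proves the claim.

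It follows that each point of $M\setminus Z$ has a neighborhood disjoint from $\Bb$. By (R2) and (R3), it also follows that for $\Hh^{n-2}$-almost every $q\in Z$,
\[
\dist(p-q,L_q)=o(|p-q|)\qquad\text{as }p\to q,\ p\in\Bb .
\]
Hence $Z$ is the union of an $\Hh^{n-2}$-null set and countably many compact sets $K$ with the following property. There are $\rho_0>0$ and an $(n-2)$-plane $L$, with orthogonal projection $\Pi$, such that
\begin{equation}\label{cone}
|\Pi^\perp(p-q)|\le\tfrac1{10}|p-q|\qquad\text{for all $q\in K$ and $p\in\Bb$ with $\dist(p,K)<\rho_0$.}
\end{equation}
The null set can be covered by balls with $\sum\rho_i^{n-2}$ arbitrarily small. So it suffices to show the same for $\Bb_\rho=\Bb\cap\{\dist(\cdot,K)<\rho\}$ when $\rho$ is small. If $n=2$, this set is empty by \eqref{cone}.

Let $n\ge3$. By Vitali's lemma, there are disjoint balls $B(p_i,r_i)$ with $p_i\in\Bb_\rho$ and $r_i=\dist(p_i,K)$, such that the balls $B(p_i,5r_i)$ cover $\Bb_\rho$. Apply \eqref{cone} to $p_i$ and to $p_j$, with $q\in K$ nearest to $p_i$. For $i\ne j$ this gives $|\Pi^\perp(p_i-p_j)|\le\frac3{10}|p_i-p_j|$, and therefore $|\Pi p_i-\Pi p_j|\ge\frac7{10}(r_i+r_j)$. Also $\frac9{10}r_i\le\dist(\Pi p_i,\Pi K)\le r_i$. Thus the balls in $L$ with centers $\Pi p_i$ and radii $r_i/2$ are disjoint, and
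\[
\sum r_i^{n-2}\le C\,\Hh^{n-2}\big(\{y\in L:0<\dist(y,\Pi K)<2\rho\}\big).
\]
Since $\Pi K$ is compact, the right side tends to zero with $\rho$.
\end{proof}

Now fix $t_\pm$, $\theta_0$ and $a$ as in Lemma \ref{lem_dilation}. Choose $t_-'\in(z_-,t_-)$ and $t_+'\in(t_+,z_+)$, and choose $R\geq1$ with $U\cap\{t_-'\le z\le t_+'\}\subset B(0,R)$.

\begin{proposition}[approximation by containers]\label{prop_approx}
There are $\eps_j$-containers $(N_j,\varphi_j)$ with $\eps_j\to0$ and $a(N_j)\to a$, such that
\[
\limsup_{j\to\infty}\int_{W_j}\Psi(|\nu_z|,\varphi_j)\le\int_{S\cap\{t_-\le z\le t_+\}}\Psi(|\nu_z|,0)+2\int_D\Psi(|\nu_z|,\pi/3).
\]
Near each compact subset of $S\cap\{t_-<z<t_+\}$, the hypersurfaces $W_j$ are eventually single graphs on which $\varphi_j=0$, and they converge to $S$ in $C^1$.
\end{proposition}

\begin{proof}
Fix $\alpha<\pi/3$ and $\eps>0$. For small $\delta>0$ the compact set
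\[
P=\{x\in U:\ \delta/2\le d\le3\delta,\ t_-'\le z\le t_+'\}
\]
lies in the set $O$ of Lemma \ref{lem_bad}. Finitely many of the balls from that lemma cover $\Bb\cap P$. These will be the exceptional balls.

\smallskip
\emph{Step 1: the angle function.} There is a smooth function $\Theta:P\times\mathbb S^n\to[0,\alpha]$ that equals $0$ near $\Kk_S$, equals $\alpha$ near $\Kk_D$, and satisfies
\begin{equation}\label{Theta}
|\nabla_\nu\Theta(x,\nu)|\le\ell<1\qquad\text{for $x$ outside the exceptional balls.}
\end{equation}
Indeed, the fibers of $\Kk_S$ and $\Kk_D$ over $x$ are disjoint compact subsets of $\mathbb S^n$. If $x\notin\Bb$, their distance exceeds $\alpha$. So there is a smooth function $\mathbb S^n\to[0,\alpha]$ with the required values near the two fibers, and with gradient less than $1$ if $x\notin\Bb$. Since $\Kk_S$ and $\Kk_D$ are closed, the same function works on a neighborhood of $x$. If $x\in\Bb$, we take this neighborhood inside an exceptional ball. A finite partition of unity in $x$ now gives $\Theta$.

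\smallskip
\emph{Step 2: a piecewise smooth approximation.} We follow Richberg's method \cite{Richberg}. Let $0<\lambda\ll\delta$ and $d_\lambda=d-\lambda|x|^2$. Given $p\in P$, choose $(p,\nu)\in\Kk$ and let $y=p-d(p)\nu$. The principal curvatures of $M$ at $y$ with respect to $\nu$ satisfy $\kappa_i\le1/d(p)$ and $\sum\kappa_i=0$.

Let $d'$ be the distance to a small piece of hypersurface tangent to $M$ at $y$, with the same principal directions and with principal curvatures $\kappa_i'=\kappa_i-\lambda$. Seen from $p$, this piece lies behind $M$. So near $p$ the function $d'$ is smooth and $d'\ge d$, with equality at $p$. The Hessian $\mathsf H$ of $d'$ at $p$ annihilates $\nu$, and its other eigenvalues are $-\kappa_i'/(1-d(p)\kappa_i')$. Hence $\mathsf H\le2/\delta$ and $\tr\mathsf H\le n\lambda$.

Put $g_p=d'-\lambda|x|^2+|x-p|^4$. The direction of $\nabla g_p(p)$ is $\cos s\,\nu+\sin s\,w$, where $w\perp\nu$ is a unit vector and $|s|\le C\lambda$. The trace of $D^2g_p(p)$ over the orthogonal hyperplane is
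\[
\cos^2s\,\tr\mathsf H+\sin^2s\,\big(\tr\mathsf H-\mathsf H(w,w)\big)-2n\lambda\le-n\lambda+C\lambda^2/\delta<0 .
\]
So on a small ball $B_p$ about $p$, of radius at most $\lambda$, the superlevel sets of $g_p$ are strictly mean convex and $|\nabla g_p-\nu|\le C\lambda$. Subtract from $g_p$ a constant in $(0,\lambda)$, so small that still $g_p>d_\lambda$ on $\partial B_p$. Now $g_p(p)<d_\lambda(p)$.

Choose finitely many of these functions, $g_i$ on $B_i$, such that the sets $\{g_i<d_\lambda\}$ cover $P$. Put $g(x)=\min\{g_i(x):x\in B_i\}$. An index $i$ never attains the minimum near $\partial B_i$, so $g$ is locally a minimum of finitely many smooth functions. By Sard's theorem, after a small change of the subtracted constants, the hypersurfaces $\{g_i=c\}$ have linearly independent normals at their common points for almost every $c$.

Let $\lambda\to0$ along a sequence. Then $g\to d$ uniformly on $P$. Since $\Kk$ is closed, $\nabla g\to\nabla d$ boundedly almost everywhere. Put $\tilde\Psi(x,\nu)=\Psi(|\nu_z|,\Theta(x,\nu))\,1_{\{t_-\le z\le t_+\}}$. The coarea formula gives
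\[
\int_\delta^{2\delta}\int_{\{g=c\}}\tilde\Psi\Big(x,\frac{\nabla g}{|\nabla g|}\Big)\,dc\longrightarrow\int_{U\cap\{\delta<d<2\delta\}}\tilde\Psi(x,\nabla d)\,dx .
\]
Parametrize the last domain by $y+t\nu$, with $y$ a nearest point on $M$. The Jacobian $\prod(1-t\kappa_i)$ is at most $1$, since the factors are nonnegative and have mean $1$. By \eqref{onesided}, only one side of $S$ is used, and at most two sides of $D$ are used. So the limit is at most $\delta J$, where
\[
J=\int_{S\cap\{t_--2\delta\le z\le t_++2\delta\}}\Psi(|\nu_z|,0)+2\int_D\Psi(|\nu_z|,\alpha).
\]
Fix a small $\lambda$ and a generic $c\in(\delta,2\delta)$ with $\int_{\{g=c\}}\tilde\Psi\le J+\eps$. We take $\lambda$ so small that $\Theta$ is locally constant near all the pairs $(x,\nabla g_i/|\nabla g_i|)$.

\smallskip
\emph{Step 3: rounding the corners.} Choose cutoffs $\psi_i\in C_c^\infty(B_i)$ equal to $1$ near $\{g_i\le d_\lambda\}$. For large $m$ put
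\[
\hat g=-\frac1m\log\sum_i\psi_ie^{-mg_i},\qquad w_i=\psi_ie^{-m(g_i-\hat g)} .
\]
The weights $w_i\geq0$ have sum one. As $m\to\infty$ we have, uniformly on $P$, that $\hat g\to g$, that $\nabla\hat g=\sum w_i\nabla g_i+o(1)$, and that
\begin{equation}\label{softmin}
D^2\hat g=\sum w_iD^2g_i-m\sum w_i(\nabla g_i-\nabla\hat g)\otimes(\nabla g_i-\nabla\hat g)+o(1).
\end{equation}
Let $N$ be the part of $\{x\in P:\hat g>c\}\cup\{x\in U:d>3\delta\}$ in the open slab. By linear independence, $|\nabla\hat g|$ is bounded away from zero on $\partial N$. So $\partial N$ is smooth, and $\II\ge-C$ with $C$ independent of $m$. Put $\varphi(x)=\Theta(x,\nu(x))$.

We check (i) and (ii) of Definition \ref{def_container} for large $m$. It suffices to do so along a convergent sequence of boundary points $x_m$ at which the weights converge. If only one limit weight is positive, then $\liminf H(x_m)>0$ by \eqref{softmin}, and $\nabla\varphi(x_m)=0$ for large $m$. If at least two are positive, the corresponding gradients cannot both be normal in the limit. Then $H(x_m)\to\infty$ by \eqref{softmin}. The operator norm of $\II$ is at most $H+C$, so outside the exceptional balls \eqref{Theta} gives $|\nabla\varphi|\le\ell H+C<H$.

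Locally, $\partial N$ and $\{g=c\}$ are uniformly Lipschitz graphs, and the gradients converge almost everywhere. Thus $\int_W\Psi(|\nu_z|,\varphi)\le J+2\eps$ for large $m$.

Finally, consider the part of $P$ near a given compact subset of $S$. If $\delta$ is small, nearest points are unique there. So $\nabla\hat g$ is uniformly close to $\nabla d$ when $\lambda$ is small and $m$ is large. Hence $\partial N$ is there a single graph, $C^1$-close to $S$, on which $\varphi=0$. By Lemma \ref{lem_dilation}, this also gives Definition \ref{def_container}(iii). The proposition follows by letting $\alpha\to\pi/3$, $\eps\to0$ and $\delta\to0$.
\end{proof}

\section{Uniqueness of the catenoid and the $Y$-catenoid}\label{sec_proof}

We now compare the capillary inequality with the dilation identity.

\begin{proof}[Proof of Theorem \ref{main_thm}]
Recall that $M$ is assumed not to be a pair of parallel planes. Let $B$ be a small ball centered on $S$, and let $X$ be a vector field as in Theorem \ref{thm_cap}. For large $r$, apply that theorem to the containers of Proposition \ref{prop_approx} and let $j\to\infty$. By \eqref{dilation} and the formula for $\Psi(\cdot,0)$,
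\[
\int_D\big(n-1+\nu_z^2-2\Psi(|\nu_z|,\pi/3)\big)+c\Big(\int_S\min\{|\nu_z|,\cos\theta_0\}\,X\cdot\nu\Big)^2\le O(r^{1-n}),
\]
where $c>0$ does not depend on $r$. Let $r\to\infty$. By Lemma \ref{lem_weights}, both terms on the left vanish in the limit. Thus every face in $D$ is either horizontal ($\nu_z^2\equiv1$) or vertical ($\nu_z\equiv0$), and
\begin{equation}\label{rigid}
\int_S|\nu_z|\,X\cdot\nu=0 .
\end{equation}

\begin{claim}[catenoidal ends]\label{claim_ends}
The face $S_\pm$ lies in a catenoid $C_\pm$ with vertical axis and waist radius $\kappa^{1/(n-1)}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_ends}]
In \eqref{rigid} take a multiple of $X=\partial_j\psi\,\ee_i-\partial_i\psi\,\ee_j$, where $i,j\le n$ and $\psi\in C_c^\infty(B)$. Then $X\cdot\nu=\xi\cdot\nabla\psi$, where $\xi=\nu_i\ee_j-\nu_j\ee_i$ is tangent to $S$ and divergence free on $S$. Hence $\xi\cdot\nabla\nu_z=0$ on the ends. There the fields $\xi$ span the tangent spaces of the level sets of $z$.

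So, near infinity, $|\nabla u_\pm|$ is constant on each level set of $u_\pm$. These level sets are therefore parallel hypersurfaces of $\RR^n$, and by the minimal surface equation each has constant mean curvature. By Alexandrov's theorem \cite{Alexandrov} they are concentric spheres. Thus the end is part of a catenoid, whose waist radius is determined by \eqref{expansion}. The claim follows by analyticity.
\end{proof}

We will use the following observation. Suppose that a union of faces contains either none or all three of the sheets at each triple junction in some open set. Then it is stationary in that set. This is clear away from $Z$, and $Z$ is removable because $\Hh^{n-1}(Z)=0$ and the area ratios are bounded.

At a triple junction the three tangent planes are distinct. So at most one sheet lies in $C_+$, at most one lies in $C_-$, and at most one is horizontal.

\begin{claim}[no vertical faces]\label{claim_vertical}
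Every face in $D$ is horizontal.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_vertical}]
A stationary varifold with compact support is zero. So if there are vertical faces, there is a triple junction at which one or two of the sheets are vertical. We show that its edge is then locally a piece of a horizontal round sphere. This is a contradiction, because the vertical sheet would be a piece of a round cylinder, which is not minimal.

With suitable signs the three normals sum to zero along the edge. If two sheets are vertical, the third also has $\nu_z=0$ along the edge. Then the edge lies in the waist of $C_+$ or $C_-$. If exactly one sheet is vertical, the other two have the same value of $|\nu_z|$ along the edge. So neither is horizontal, and they lie in $C_+$ and $C_-$. At distance $\rho$ from its axis, $C_\pm$ has $1-\nu_z^2=\kappa^2\rho^{2-2n}$. Thus each point of the edge has the same distance $\rho$ from the two axes. If $l$ is the distance between the axes, the inner product of the outward normals of $C_+$ and $C_-$ is
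\[
\kappa^2\rho^{2-2n}\Big(1-\frac{l^2}{2\rho^2}\Big)\pm\big(1-\kappa^2\rho^{2-2n}\big).
\]
This rational function tends to $\pm1$ at infinity, so its absolute value equals $1/2$ for only finitely many $\rho$. Hence $\rho$ is locally constant along the edge, as required.
\end{proof}

Suppose that $M$ has no triple junction. Then $D$ is stationary, hence empty. Also $S_+$ is stationary, so its closure is all of $C_+$ by the constancy theorem. Thus $C_+$ contains both ends of $M$, and $M=C_+$ is a catenoid.

Otherwise, each triple junction has one sheet in $S_+$, one in $S_-$, and one horizontal sheet. The edge at such a point is a piece of a sphere $\Lambda\subset\{z=t\}$ that is a level set of both $C_+$ and $C_-$. These catenoids are therefore coaxial. They are distinct and have the same waist radius, so they are mirror images in $\{z=t\}$ and meet only in $\Lambda$. Hence all triple junctions lie in $\Lambda$, and each of $S_+$, $S_-$ and $D$ is stationary in $\RR^{n+1}\setminus\Lambda$.

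By the convex hull property and the constancy theorem, the closure of $D$ is the flat disk bounded by $\Lambda$. Again by constancy, $S_\pm$ agrees up to a null set with a union of components of $C_\pm\setminus\Lambda$. Only one component is present at the triple junction, and it must be the one containing the end, namely $C_\pm\cap\{\pm(z-t)>0\}$. The three pieces meet at equal angles along $\Lambda$. Thus $M$ is a $Y$-catenoid.
\end{proof}

\end{document}
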